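\documentclass[11pt,leqno]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\def\R{\mathbb R}\def\C{\mathbb C}\def\Z{\mathbb Z}\def\T{\mathbb T}\def\B{\mathbb B}
\def\id{\mathrm{id}}\def\Diff{\mathrm{Diff}}\def\pr{\mathrm{pr}}\def\dist{\mathrm{dist}}
\def\Re{\mathrm{Re}\,}\def\Im{\mathrm{Im}\,}
\def\cE{\mathcal E}\def\cF{\mathcal F}\def\cW{\mathcal W}\def\cD{\mathcal D}
\def\cB{\mathcal B}\def\cN{\mathcal N}\def\cK{\mathcal K}
\def\qand{\quad\text{and}\quad}
\newtheorem{theo}{Theorem}\renewcommand{\thetheo}{\Alph{theo}}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{fact}[proposition]{Fact}
\newtheorem{coro}[proposition]{Corollary}
\newtheorem{question}[proposition]{Question}
\theoremstyle{definition}
\newtheorem{definition}[proposition]{Definition}

\begin{document}
\title{Analytic maps near the identity renormalize to every analytic dynamics}
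\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We solve the Ruelle--Takens realization problem on tori in the real analytic category. Let $V$ be a torus of dimension at least $2$, or any closed analytic manifold $\T^2\times M$. Each analytic diffeomorphism of $V$ isotopic to the identity is \emph{equal} to a total renormalization of a map which lies in any prescribed neighborhood of the identity for the analytic topology. The complex domain of this map cannot be fixed in advance. On a fixed and arbitrarily large complex domain, we show that the renormalizations of close to identity maps of the ball are dense among the orientation preserving analytic embeddings, as asked by Turaev.
\end{abstract}
\tableofcontents

\section*{Introduction}
\subsection{Statements of the main theorems}
Put $\T=\R/\Z$ and let $\B^n\subset\R^n$ be the closed unit ball. Given a compact analytic manifold $V$, let $\Diff^\omega(V)$ be its group of analytic diffeomorphisms, and $\Diff_0^\omega(V)$ the subgroup of those which are smoothly isotopic to the identity. We use the analytic case of a notion of Berger, Gourmelon and Helfter \cite{BGH}.

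\begin{definition}
Let $g,G\in\Diff^\omega(V)$. We call $G$ a \emph{renormalization} of $g$ if there are a submanifold with corners $\Delta\subsetneq V$ and an analytic local diffeomorphism $H$, defined near the closure of $\Delta$, such that:
\begin{itemize}
\item $H$ is a bijection from $\Delta$ onto $V$;
\item the points of $\Delta$ return to $\Delta$ in bounded time, and $H$ conjugates the first return map to $G$.
\end{itemize}
The renormalization is \emph{total} when $\bigcup_{j\ge0}g^j(\Delta)=V$.
\end{definition}

In their work on turbulence, Ruelle and Takens \cite{RT} began to investigate which maps arise as renormalizations of perturbations of the identity. They treated $C^n$-small perturbations on the $n$-torus. With Newhouse \cite{NRT} they reached $C^\infty$-small perturbations, at the price of one dimension. Turaev \cite{Tu} obtained a dense set of embeddings of $\B^n$ from $C^r$-small perturbations, for any $r\le\infty$. Then \cite{BGH} obtained all the maps of $\Diff^r_0(\T\times M)$, for $M$ closed of positive dimension, by total renormalization.

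The construction of \cite{BGH} cuts and pastes maps with bump functions, and the analytic case is left open there. Even the analytic version of Turaev's density theorem is stated as an open problem, attributed to Turaev. The closest analytic results that we know are approximation theorems for area preserving maps of surfaces \cite{GTS,GT}; see \cite{BFP,GM} for their use in fluid and celestial mechanics.

We give $\Diff^\omega(V)$ its usual inductive limit topology. A set is open if, for each complex neighborhood of $V$, its trace on the maps which extend to this neighborhood is open for uniform convergence there. Our first result is the exact and total realization for this topology.

\begin{theo}\label{A}
Let $V=\T^2\times M$, where $M$ is a closed connected analytic manifold, possibly a point. Let $\cN$ be a neighborhood of the identity in $\Diff^\omega(V)$. For each $G\in\Diff^\omega_0(V)$ there is $g\in\cN$ of which $G$ is a total renormalization.
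\end{theo}

This covers all the tori $\T^n$ with $n\ge2$. On the circle the statement fails already in class $C^2$ \cite{BGH}. We will prove more in Theorem \ref{D}: for each $\varepsilon>0$, the maps which renormalize to $G$ accumulate, on some complex neighborhood of $V$, on the time $\varepsilon$ map of the vector field $\sin^2(7\pi s)\partial_s$. Thus one explicit map serves for all $G$.

The second result answers Turaev's problem, with a stronger notion of closeness.

\begin{theo}\label{B}
Let $n\ge2$ and let $G:\B^n\to\R^n$ be an orientation preserving analytic embedding. There is a neighborhood $U$ of $\B^n$ in $\C^n$ such that, for all $R>1$ and $\delta>0$, one can find $g\in\Diff^\omega(\B^n)$, an integer $p\ge2$ and an affine embedding $\psi:\B^n\to\B^n$ satisfying:
\begin{enumerate}
\item $g$ is holomorphic and $\delta$-close to the identity on the ball of radius $R$ of $\C^n$;
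\item $g^j(\psi(\B^n))$ is disjoint from $\psi(\B^n)$ for $0<j<p$;
\item $\psi^{-1}\circ g^p\circ\psi$ is $\delta$-close to $G$ on $U$.
\end{enumerate}
\end{theo}

As in \cite{Tu}, the renormalized iterates here are embeddings; we do not ask them to send $\B^n$ onto itself.

One might hope to have both the exactness of Theorem \ref{A} and the prescribed complex domain of Theorem \ref{B}. This is impossible, even if $g$ is allowed to be far from the identity.

\begin{theo}\label{C}
For all $n\ge2$ and $\rho>0$, some $G\in\Diff_0^\omega(\T^n)$ is not a renormalization of any $g\in\Diff^\omega(\T^n)$ which extends holomorphically to $\{|\Im x|<\rho\}$.
\end{theo}

\subsection{Applications and open problems}
Theorem \ref{A} brings near the identity each property of analytic dynamics which is preserved by inducing. For instance:

\begin{coro}\label{vol}
If $G$ preserves an analytic volume form, then the map $g$ of Theorem \ref{A} can be chosen to preserve one too. It is ergodic, has positive entropy or has non-zero Lyapunov exponents if and only if the same holds for $G$.
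\end{coro}

The form preserved by $g$ depends on $g$, and our proof uses both circle factors of $V$. So the following remain open.

\begin{question}
Does Theorem \ref{A} hold among the maps preserving a given volume or symplectic form? Does it hold on $\T\times M$ for each closed $M$ of positive dimension?
\end{question}

\subsection{Sketch of proof}
We renormalize twice, once along each circle factor.

\paragraph{Words.} Take a map with $K$ parabolic hypersurfaces and unfold them. A slow passage through a hypersurface can produce a large map $A_j$, as in \cite{NRT}, provided that $A_j$ commutes with the rotations of the circle. Between two hypersurfaces we can insert by surgery any small map $h_j$. The return map is then a word $h_KA_K\cdots h_1A_1$. This is a form of parabolic implosion \cite{La}. Long words can approximate $G$, but this does not suffice: the size allowed for the $h_j$ decreases with $K$, and we cannot compare it with the error. The closedness argument of \cite{BGH} breaks down here.

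\paragraph{Seven letters suffice.} We keep $K=7$ and renormalize the word itself along the other circle. The letters $A_j$ are not required to be small. So we can store in them an arbitrarily long approximation scheme for $G$, which the orbits read one step at a time. The size allowed for the $h_j$ no longer depends on the accuracy of this scheme.

\paragraph{Removing the error.} As in \cite{BGH}, we enlarge a fundamental domain to a definite size and correct the error there. Two difficulties are specific to analytic maps. The correction is felt along the whole orbit, and each composition shrinks the complex domain. We overcome both by constructing corrections whose singularities come close to the real locus only over two arcs. The equation can then be written so that an orbit meets these singularities only at its first step. There is no loss of domain any more, the linearized equation is Fredholm, and the contraction principle applies.

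Theorem \ref{B} follows from a local version of the first step. Theorem \ref{C} follows from counting parameters by $\epsilon$-entropy, in the manner of Kolmogorov and Tikhomirov \cite{KT}.

\section{Words and their renormalizations}
\subsection{Complex extensions}
Until the end of Section \ref{sec3}, $V=\T^2\times M$. Its points are written $X=(s,z)$ with $z=(t,y)\in\T\times M$. We put $\tilde V=\R\times\T\times M$ and $\tau(s,z)=(s+1,z)$. A map and its lift to $\tilde V$ are denoted by the same letter, and $\exp(Z)$ is the time one map of a field $Z$.

By the Morrey--Grauert theorem we may assume that $M$ is an analytic submanifold of some $\R^d$. Let $M_\C\subset\C^d$ be a small complexification. For small $\rho$ and an interval $I$ we set
\begin{gather*}
V_\rho=\{X\in(\C/\Z)^2\times M_\C:|\Im X|<\rho\},\\
Q(I,\rho)=\{(s,z):\Re s\in I,\ |\Im s|<\rho,\ |\Im z|<\rho\}.
\end{gather*}
A holomorphic map or a linear operator is \emph{real} if it commutes with complex conjugation.

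Let $\pr$ be the holomorphic extension of the nearest point retraction onto $V$. At a point of $V_\rho$, its differential $\Pi$ is a projection onto the tangent space. For small $v\in\C^{2+d}$ put $X\oplus v=\pr(X+v)$. For $X'$ near $X$, let $X'\ominus X$ be the small tangent vector $v$ at $X$ such that $X\oplus v=X'$. On the coordinates $s,t$ these are the usual sum and difference.

A \emph{polynomial function} is a trigonometric polynomial in $s,t$ whose coefficients are polynomials in $y$. A \emph{polynomial field} is the image by $\Pi$ of a map whose components are polynomial functions.

\begin{fact}\label{OW}
For each $a>0$ there is $\rho>0$ such that every holomorphic function or vector field on $V_a$ is a uniform limit of polynomial ones on $\overline{V_\rho}$.
\end{fact}
\begin{proof}
Expand in Fourier series in $s,t$ and compose the coefficients with $\pr$. A compact subset of $\R^d$ has a basis of polynomially convex neighborhoods in $\C^d$, so the Oka--Weil theorem applies.
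\end{proof}

\subsection{Straightening maps}
We say that $\Psi$ \emph{straightens} a diffeomorphism $g$ of $\tilde V$ if $g\circ\Psi=\Psi\circ\tau$. If $\Psi$ is defined for $s$ in an interval of length $>1$, this equation extends it to all of $\tilde V$. The next lemma is the usual description of renormalization by commuting pairs; compare \cite{Yo} and \cite[Appendix A]{BGH}.

\begin{lemma}\label{crit}
Let $g$ be an analytic diffeomorphism of $\tilde V$ which commutes with $T:(s,z)\mapsto(s+\ell,z)$, where $\ell>0$. Let $G\in\Diff_0^\omega(V)$ have a lift which moves $s$ by less than $N-2$. Assume that an analytic local diffeomorphism $\Psi$ of $\tilde V$, homotopic to the identity, straightens $g$ and satisfies
\[\Psi\circ\tau^N=T\circ\Psi\circ G.\]
Then $G$ is a total renormalization of the map induced by $g$ on $\tilde V/T$. Its domain is the image of $\Psi([0,1)\times\T\times M)$, and $H=\Psi^{-1}$ modulo $\tau$.
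\end{lemma}
\begin{proof}
The map $S=\tau^N\circ G^{-1}$ commutes with $\tau$, increases $s$ by an amount between $2$ and $2N$, and satisfies $\Psi\circ S=T\circ\Psi$. Hence $\Psi$ is proper. So it is a covering, and a diffeomorphism since it is homotopic to the identity. It conjugates the action of $\tau$ on $\tilde V/S$ to that of $g$ on $\tilde V/T$.

The closure of $D=[0,1)\times\T\times M$ embeds in $\tilde V/S$. For $X\in\tilde V$ and $k\in\Z$, exactly one integer $j_k$ satisfies $\tau^{j_k}(X)\in S^k(D)$, and $j_k$ increases strictly with $k$. So each backward orbit meets the image of $D$. If $X\in D$, the first return time is $j_1$, which is bounded. The return point $S^{-1}\tau^{j_1}(X)$ equals $G(X)$ modulo $\tau$.
\end{proof}

\subsection{Reduction of the main theorem to two propositions}
\begin{definition}
A map of $V$ is \emph{$s$-elementary} if it has one of the forms
\[(s,z)\mapsto(s,\exp(Y)(z))\quad\text{or}\quad(s,z)\mapsto(s+v(z),z),\]
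where the field $Y$ and the function $v$ are real and polynomial. An \emph{$s$-word of size $(\rho,\eta)$} is a composition
\[h_7\circ A_7\circ\dots\circ h_1\circ A_1\]
in which each $A_j$ is $s$-elementary and each $h_j\in\Diff^\omega(V)$ is holomorphic and $\eta$-close to the identity on $V_\rho$. Exchanging $s$ and $t$ defines the \emph{$t$-elementary} maps and the \emph{$t$-words}.
\end{definition}
No bound is imposed on the $A_j$. Let $P_\varepsilon=\exp(\varepsilon\sin^2(7\pi s)\partial_s)$.

\begin{proposition}\label{P1}
For all $\varepsilon,\rho>0$ there is $\rho'>0$ with the following property. For each $\delta>0$ there is $\eta>0$ such that every $s$-word of size $(\rho,\eta)$ is a total renormalization of a map $\delta$-close to $P_\varepsilon$ on $V_{\rho'}$.
\end{proposition}

\begin{proposition}\label{P2}
For each $G\in\Diff_0^\omega(V)$ there is $\rho>0$ such that, for every $\eta>0$, $G$ is a total renormalization of a $t$-word of size $(\rho,\eta)$. The domain is bounded by two graphs of the form $s=\phi(z)$.
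\end{proposition}

Both renormalizations will be given by Lemma \ref{crit}. Together they yield:

\begin{theo}[Main]\label{D}
For all $G\in\Diff_0^\omega(V)$ and $\varepsilon>0$, there are $\rho>0$ and a sequence $g_k\in\Diff^\omega(V)$ converging to $P_\varepsilon$ uniformly on $V_\rho$, such that $G$ is a total renormalization of each $g_k$.
\end{theo}
\begin{proof}
By Proposition \ref{P2}, $G$ is a total renormalization of $t$-words $F_k$ of sizes $(\rho_0,\eta_k)$ with $\eta_k\to0$. Let $\Delta_k$ and $H_k$ be the domains and the rescaling maps. The exchange of $s$ and $t$ conjugates $F_k$ to an $s$-word. So by Proposition \ref{P1}, $F_k$ is a total renormalization of a map $g_k$, with rescaling map $H'_k$, and $g_k\to P_\varepsilon$ on a fixed $V_\rho$.

A first return map of a first return map is a first return map. Thus $G$ is a total renormalization of $g_k$, with domain $H_k'^{-1}(\Delta_k)$ and rescaling map $H_k\circ H_k'$. This domain is a submanifold with corners, because $\partial\Delta_k$ is transverse to the discontinuity set $\{t=0\}$ of $H_k'^{-1}$.
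\end{proof}

\begin{proof}[Proof of Theorem \ref{A} and Corollary \ref{vol}]
For small $\varepsilon$ the map $P_\varepsilon$ is interior to $\cN$. Hence $g_k\in\cN$ for large $k$.

In Lemma \ref{crit}, a $G$-invariant analytic volume form lifts to a form invariant by $\tau$ and $S$. Its image by $\Psi$ descends to a $g$-invariant form. We apply this twice. The properties listed in the corollary are preserved by inducing with bounded return time on a set which meets every orbit.
\end{proof}

\section{Realization of words near a parabolic map}\label{sec2}
\begin{proof}[Proof of Proposition \ref{P1}]
Put $w=-\cot(7\pi s)/(7\pi\varepsilon)$, so that $\xi_\infty:=\varepsilon\sin^2(7\pi s)\partial_s=\partial_w$. The function $w$ vanishes at the points $s_j=(j+\frac12)/7$. The field
\[\xi_N=\Big(1+\frac{\pi^2w^2}{N^2}\Big)\partial_w=\varepsilon\Big(\sin^2(7\pi s)+\frac{\cos^2(7\pi s)}{(7\varepsilon N)^2}\Big)\partial_s\]
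takes time exactly $N$ to go from $s_{j-1}$ to $s_j$.

Let $F=h_7A_7\cdots h_1A_1$ be an $s$-word of size $(\rho,\eta)$. According to the form of $A_j$, put
\[X_j=\xi_N+\frac YN\quad\text{or}\quad X_j=\frac N{N-v(z)}\,\xi_N.\]
Consider the flow boxes $\kappa_j^-(\sigma,z)=\exp(\sigma X_j)(s_{j-1},z)$ and $\kappa_j^+(\sigma,z)=\exp(\sigma X_j)(s_j,z)$. In both cases,
\begin{equation}\label{transit}
\kappa_j^-\circ\tau^N=\kappa_j^+\circ A_j .
\end{equation}
As $N\to\infty$, the field $X_j$ tends to $\xi_\infty$, and for $|\sigma|\le5$ the maps $\kappa_j^\pm$ tend to inverses of the charts $(w,z)$. Since $Y$ and $v$ are polynomial, these convergences hold on complex neighborhoods which do not depend on $F$.

Let $O_j$ be the arc $\{|w|\le3\}$ around $s_j$, and $J_j=O_{j-1}\cup[s_{j-1},s_j]\cup O_j$. The map
\[\gamma_j=\kappa_{j+1}^-\circ h_j\circ(\kappa_j^+)^{-1}\]
conjugates $\exp(X_j)$ to $\exp(X_{j+1})$, because $h_j$ commutes with $\tau$. If $N$ is large, depending on $F$, then $\gamma_j$ is $O(\eta)$-close to the identity on a complex neighborhood of $O_j\times\T\times M$. This neighborhood and the implied constant depend only on $\varepsilon$ and $\rho$.

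The gluing Lemma \ref{glue} provides real maps $\chi_j$ with $\chi_j=\chi_{j+1}\circ\gamma_j$, which are $O(\eta)$-close to the identity on fixed complex neighborhoods of $J_j\times\T\times M$. The maps $\chi_j\circ\exp(X_j)\circ\chi_j^{-1}$, taken near $[s_{j-1},s_j]\times\T\times M$, agree on the overlaps. They define $g\in\Diff^\omega(V)$, which is $\delta$-close to $P_\varepsilon$ on a fixed $V_{\rho'}$ if $\eta$ is small and $N$ is large.

Lift everything to $\tilde V$, and let $\Psi_j$ be the straightening map of $g$ which extends $\chi_j\circ\kappa_j^-$. It is given by this formula as long as the flow line stays over $J_j$. Near the end of $J_j$, (\ref{transit}) gives $\Psi_j\circ\tau^N=\Psi_{j+1}\circ h_j\circ A_j$. By analyticity this holds everywhere. As $\Psi_8=\tau\circ\Psi_1$, we obtain $\Psi_1\circ\tau^{7N}=\tau\circ\Psi_1\circ F$. Lemma \ref{crit} concludes.
\end{proof}

\section{Renormalization of words}\label{sec3}
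This section proves Proposition \ref{P2}.

\subsection{Approximation by two families of vector fields}
The following argument is of Anders\'en--Lempert type \cite{AL}; see also \cite{BGH,BT}.

\begin{lemma}\label{control}
Let $G\in\Diff_0^\omega(V)$ and $a>0$. There is $\rho_0>0$ such that, for each $\delta>0$, there are real polynomial fields $Z_u=Z'_u+Z''_u$ with the following properties:
\begin{enumerate}
\item $Z'_u$ is independent of $t$, $Z''_u$ is independent of $s$, and both are trigonometric polynomials in $u\in\T$;
\item the flow $(\Gamma_u)_{0\le u\le1}$ of $(Z_u)$ is defined on $V_{\rho_0}$ and takes its values in $V_a$;
\item the lift of $\Gamma_1$ is $\delta$-close to a fixed lift of $G$ on $V_{\rho_0}$.
\end{enumerate}
\end{lemma}
\begin{proof}
Approximate a smooth isotopy by an analytic map, correct it affinely in $u$ at the endpoints, and apply $\pr$. This gives an analytic isotopy $(G_u)$ from $\id$ to $G$. By Fact \ref{OW}, its generating fields are limits of polynomial fields on some $V_{a'}$ with $a'\le a$. Choose $\rho_0$ so that $G_u(V_{2\rho_0})\subset V_{a'/2}$ for all $u$.

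Call a polynomial field \emph{simple} if it is independent of $s$ or of $t$. Consider $E=e^{2\pi i(js+kt)}Y(y)$ with $jk\neq0$. If $Y$ has no component along $\partial_s$, then $[e^{2\pi ijs}\partial_t,e^{2\pi ikt}Y]=2\pi ikE$. If $Y$ is parallel to $\partial_s$, then $[e^{2\pi ikt}\partial_s,e^{2\pi ijs}Y]=2\pi ijE$. So each real polynomial field is a finite sum of real simple fields and of brackets of such fields.

Replace the generating field by one which is polynomial and piecewise constant in $u$. Then use the product formulas
\begin{align*}
\exp(Y_1+Y_2)&=\lim_{l\to\infty}\big(\exp(\tfrac{Y_1}l)\exp(\tfrac{Y_2}l)\big)^l,\\
\exp([Y_1,Y_2])&=\lim_{l\to\infty}\big(\exp(-\tfrac{Y_2}l)\exp(-\tfrac{Y_1}l)\exp(\tfrac{Y_2}l)\exp(\tfrac{Y_1}l)\big)^{l^2}.
\end{align*}
By Gr\"onwall's lemma they hold uniformly on compact sets where the limit flow is defined, and the partial products stay near the limit trajectories. We obtain a piecewise constant path of simple fields satisfying 2 and 3. It remains to approximate in $L^1$ the indicator functions of its pieces by trigonometric polynomials.
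\end{proof}

\subsection{Perturbations with localized singularities}
Let $r$ be a small positive smooth function on $\T$ with $r''<2$. The function $|\Im X|^2-r(\Re s)$ is strictly plurisubharmonic. So
\[\Omega_r=\{X:|\Im X|^2<r(\Re s)\}\]
is a relatively compact, smoothly bounded, strictly pseudoconvex domain in a Stein manifold. By Kerzman's theorem \cite{Ke}, on such a domain there is a linear operator which associates to each bounded smooth $\bar\partial$-closed $(0,1)$-form $\alpha$ a solution of $\bar\partial q=\alpha$, continuous up to the boundary, with $\sup|q|\le C\sup|\alpha|$. We make this operator real by averaging it with its conjugate.

Let $\cE_\rho$ be the Banach space of vector fields which are holomorphic on $V_\rho$ and continuous on its closure. The perturbations will live on a second copy $\hat V$ of $V$, with first coordinate $x\in\T$. We mostly use on it the coordinate $w=\tan\pi x\in\R\cup\{\infty\}$. In the chart $(w,z)$, the map $\tau$ is $w\mapsto w+1$, and the elements of $\cE_\rho$ are regarded as fields which are $1$-periodic in $w$. Put $I_\pm(r)=[\pm\frac14-r,\pm\frac14+r]$. In this chart, define
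\begin{align*}
Q&=Q((-0.77,0.77),4a),\\
B_\pm&=\{X:\Re w\in I_\pm(0.51),\ |\Im X|\le\rho\},\\
\cW_\pm&=Q(\R\setminus I_\pm(0.45),10a)\cup\{|w|>1/a,\ |\Im z|<10a\}.
\end{align*}
The sets $\cW_\pm$ include $w=\infty$. What matters below is that their width does not depend on $\rho$.

\begin{lemma}\label{loc}
There are $a>b>0$ such that for every small $\rho>0$ there are $r_0,\rho',C>0$ with the following property. Let $e\in\cE_\rho$, let $\psi$ be a holomorphic vector field on $Q$ with $\sup|\psi|<r_0$, and put $\Psi=\id\oplus\psi$. We can associate to $(e,\psi)$ two holomorphic maps $f_\pm$ with values in $\C^{2+d}$, linear in $e$ and real when $e$ and $\psi$ are real, such that:
\begin{enumerate}
\item[(i)] $f_\pm$ is defined and bounded by $C\|e\|$ on $\hat V_{\rho'}$;
\item[(ii)] $f_\pm$ extends to $\cW_\pm$, where $|f_\pm|\le C\|e\|/(1+|w|^2)$;
\item[(iii)] $f_\pm\circ\Psi$ extends continuously to $B_\pm$, holomorphically in the interior, and is bounded there by $C\|e\|$;
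\item[(iv)] $(1+w^2)f_\pm|_{\cW_\pm}$ and $f_\pm\circ\Psi|_{B_\pm}$ depend holomorphically on $(e,\psi)$ for the supremum norms;
\item[(v)] if $\psi=0$, then $\sum_{j\in\Z}(f_+-f_-)\circ\tau^j-e$ extends holomorphically to $V_b$ and is bounded there by $C\|e\|$.
\end{enumerate}
\end{lemma}
\begin{proof}
\emph{Step 1: fragmentation of $e$.} Let $\beta_++\beta_-=1$ be a smooth partition of unity on $\T$ with $\beta_\pm$ supported in $I_\pm(0.3)$. We regard $\beta_\pm$ as functions of the real part of the first coordinate. Their derivatives are supported within distance $0.05$ of $\{0,\frac12\}$. Let $\nu:\T\to[0,1]$ be smooth, equal to $0$ within distance $0.06$ of $\{0,\frac12\}$ and to $1$ beyond distance $0.07$. Fix a small $a_0>0$ with $a_0^2|\nu''|<2$, and put $r=\rho^2+a_0^2\nu$.

The form $e\,\bar\partial\beta_+$, extended by zero, is bounded and closed on $\Omega_r$. Solve $\bar\partial q=e\,\bar\partial\beta_+$ and set
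\[e_+=\beta_+e-q\qand e_-=-\beta_-e-q.\]
These maps are holomorphic on $V_\rho$, continuous on its closure, and $e_+-e_-=e$. Moreover $e_\pm$ extends, as $-q$, to the part of $V_{a_0}$ which does not lie over $I_\pm(0.32)$. All these maps are $O(\|e\|)$.

\emph{Step 2: from periodic maps to maps on $\hat V$.} Say that a point $(x,z)$ lies over $I$ if $\tan(\pi\Re x)\in I$. Take $b_1<a_1$ and a fixed smooth interpolation $r_\pm(\Re x)$ between the value $b_1^2$ over $I_\pm(0.42)$ and the value $a_1^2$ outside $I_\pm(0.44)$. Fix $a_1$ so small that $r_\pm''<2$ for every $b_1<a_1$. Then fix $a\ll\min(a_0,a_1)$, so that $\cW_\pm\subset\Omega_{r_\pm}$. Finally fix $b_1\ll a$, so that $|\Im(w,z)|<a$ on the part of $\Omega_{r_\pm}$ lying over $I_\pm(0.42)$. We assume $r_0\ll\rho\ll b_1$.

Let $\lambda_\pm(\Re x)$ be smooth, equal to $1$ over $I_\pm(0.36)$ and to $0$ outside $I_\pm(0.39)$. By Step 1, $e_\pm\circ\Psi^{-1}$ is holomorphic and $O(\|e\|)$ on the part of $\Omega_{r_\pm}$ lying over $I_\pm(0.42)\setminus I_\pm(0.33)$. There it depends holomorphically on $(e,\psi)$. So we can solve on $\Omega_{r_\pm}$ the equation
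\[\bar\partial q_\pm=(1+w^2)\,(e_\pm\circ\Psi^{-1})\,\bar\partial\lambda_\pm,\]
and put
\[f_\pm=\lambda_\pm\cdot e_\pm\circ\Psi^{-1}-\frac{q_\pm}{1+w^2}.\]
Note that $(1+w^2)^{-1}=\cos^2\pi x$. Two statements follow:
\begin{itemize}
\item outside $I_\pm(0.33)$, the map $f_\pm$ is holomorphic on $\Omega_{r_\pm}$;
\item over $I_\pm(0.36)$, the map $f_\pm-e_\pm\circ\Psi^{-1}$ is holomorphic on $\Omega_{r_\pm}$.
\end{itemize}
Both maps are $O(\|e\|)$ and depend holomorphically on $(e,\psi)$. This gives (ii). It gives (i) as well, since $\Psi^{-1}$ moves points by much less than $\rho$. It gives (iii) and (iv), because $f_\pm\circ\Psi$ is locally either $\phi\circ\Psi$ or $e_\pm+\phi\circ\Psi$, with $\phi$ holomorphic on a domain of width $b_1\gg\rho$.

Let $\psi=0$ and $\Re w\in I_\pm(0.51)$. For $j\neq0$, the term $f_\pm\circ\tau^j$ is evaluated in $\cW_\pm$, and these terms are summable by (ii). The map $f_\pm-e_\pm$ extends to a width $b$ comparable to $b_1$, by the two statements above and Step 1. This proves (v).
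\end{proof}

Let $\cK$ be the space of polynomial fields on $\hat V$ spanned by the products $R(w)Y(z)$, where $Y$ is a polynomial field on $V$ independent of $s$, and $R$ is $(1+w^2)^{-1}$ or $(w\pm i)^{-m}$ with $m\ge2$. Like $f_\pm$, they are used as displacements in the chart $(w,z)$, and they are $O((1+|w|^2)^{-1})$ on $\cW_\pm$. With $f_\pm$ associated to $(e,0)$, put
\[\mathcal L(e,k)=\Pi\sum_{j\in\Z}(f_+-f_-+k)\circ\tau^j\in\cE_\rho.\]

\begin{lemma}\label{onto}
For small $\rho$ there is a finite dimensional subspace $\cK_0\subset\cK$, stable by conjugation, such that $\mathcal L:\cE_\rho\times\cK_0\to\cE_\rho$ has a real bounded right inverse.
\end{lemma}
\begin{proof}
By (v) and Montel's theorem, $\mathcal L(\cdot,0)=\id+\mathcal C$ with $\mathcal C$ compact. So its range is closed and of finite codimension. Modulo this range, $e$ equals $-\mathcal Ce$, which extends to $V_b$. By Fact \ref{OW}, $\mathcal Ce$ is a limit in $\cE_\rho$ of polynomial fields. Hence it suffices to show that the closure of $\mathcal L(0,\cK)$ contains the polynomial fields.

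This is a statement in one variable. For $m\ge2$ we have
\[\sum_{l\in\Z}(w+i+l)^{-m}=c_m\sum_{j\ge1}j^{m-1}e^{-2\pi j}e^{2\pi ijw},\qquad c_m\neq0.\]
Let $\mu$ be a finite complex measure on $\{|\Im w|\le\rho\}/\Z$ which annihilates the periodizations of all our functions $R$. Put $\mu_j=\int e^{2\pi ijw}d\mu$. The function $\sum_{j\ge1}\mu_je^{-2\pi j\zeta}$ is holomorphic for $\Re\zeta>\rho$, and its derivatives of positive order vanish at $\zeta=1$. So $\mu_j=0$ for $j\ge1$, and likewise for $j\le-1$. The periodization of $(1+w^2)^{-1}$ has mean $\pi$, so $\mu_0=0$. We conclude by the Hahn--Banach theorem.
\end{proof}

\subsection{Definition of the words}
Fix $G$. Let $a$ be given by Lemma \ref{loc}, and then $\rho_0$ by Lemma \ref{control}. Fix $\rho<\rho_0/4$ so small that Lemmas \ref{loc} and \ref{onto} apply and $G$ is biholomorphic on $V_{4\rho}$. Our unknown is $\mathbf e=(e,k)$, in a small ball $\cB$ of the complex Banach space $\cE_\rho\times\cK_0$. \emph{This ball will depend only on the data fixed so far.}

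Let $\delta>0$ be small, let $(Z_u)$ be given by Lemma \ref{control}, and let $N$ be large. On $V^N=\R/N\Z\times\T\times M$ consider the fields
\[Y_N+v_N\partial_t=\tfrac1NZ'_{s/N}(s,z)\qand Y'_N=\tfrac1NZ''_{s/N}(s,z),\]
where $Y_N$ has no component along $\partial_t$. Put
\[g_N=\tau\circ\exp(Y_N)\circ\exp(v_N\partial_t)\circ\exp(Y'_N).\]
We identify $V^N$ with $\hat V$ through
\begin{equation}\label{zoom}
w=\frac N\pi\tan\frac{\pi s}N.
\end{equation}
This M\"obius change of coordinates plays the role of the zoom of \cite{BGH}. As $N\to\infty$, we have $w\to s$ and $g_N\to\tau$ on bounded sets.

\begin{fact}\label{tail}
Let $|\Im s|\le1$ and $\dist(s,N\Z)\ge1$. A small change $O(|w|^{-2})$ of $w$ produces a change $O(\dist(s,N\Z)^{-2})$ of $s$, uniformly in $N$.
\end{fact}
\begin{proof}
We have $|w|\ge c\,\dist(s,N\Z)$ and
\[\tan\frac{\pi(s'-s)}N=\frac\pi N\cdot\frac{w'-w}{1+\pi^2ww'/N^2}.\]
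The last denominator is $\cos^{-2}(\pi s/N)+O(N^{-2})$, which is bounded away from $0$.
\end{proof}

Given $(e,k)$ and $\psi$, define in the chart $(w,z)$
\[h_+=\id\oplus(f_++k),\qquad h_-=\id\oplus f_-,\qquad F_N=h_-^{-1}\circ g_N\circ h_+.\]
We also put $F_\infty=h_-^{-1}\circ\tau\circ h_+$. By (i) and (ii), $h_\pm$ and $h_\pm^{-1}$ are $O(\|\mathbf e\|)$-close to the identity on a fixed complex neighborhood of $\hat V$. On sets slightly smaller than $\cW_\pm$, they move points by $O(\|\mathbf e\|/(1+|w|^2))$.

\begin{fact}\label{word}
There is $\rho_1>0$ such that, for each $\eta>0$, if $\mathbf e$ is real and small, $\psi$ is real and $N$ is large, then $F_N$ is a $t$-word of size $(\rho_1,\eta)$ in the coordinates $(\vartheta,z)=(s/N,z)$. The bound on $\mathbf e$ does not depend on $\delta$, $(Z_u)$ or $N$.
\end{fact}
\begin{proof}
The change of coordinates $\zeta:\vartheta\mapsto x$ satisfies $\tan\pi x=\frac N\pi\tan\pi\vartheta$. So it belongs to the flow of $\sin(2\pi\vartheta)\partial_\vartheta$. In the coordinate $\vartheta$, the map $F_N$ reads
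\[\zeta^{-1}\circ h_-^{-1}\circ\zeta\circ\tau\circ\exp(Y_N)\circ\exp(v_N\partial_t)\circ\exp(Y'_N)\circ\zeta^{-1}\circ h_+\circ\zeta.\]
The four factors $\zeta^{\pm1}$ and the maps $\tau$, $\exp(Y_N)$, $\exp(v_N\partial_t)$ are $t$-elementary. The field $Y_N'$ is $O(1/N)$ on a fixed complex neighborhood, because $Z''_u$ is independent of $s$. The remaining factors $h_+$ and $h_-^{-1}$ are small with $\mathbf e$.
\end{proof}

\subsection{Solution of the renormalization equation}
\begin{proof}[Proof of Proposition \ref{P2}]
Below, $o(1)$ refers to $N\to\infty$ with $(Z_u)$ fixed, and is uniform in $\mathbf e\in\cB$.

\emph{Step 1: choice of $\psi$.} We require that $\Psi=\id\oplus\psi$ straighten $F_N$ on $Q$. This means that
\begin{equation}\label{fatou}
\psi\circ\tau-\psi=(\tau^{-1}\circ F_N\circ\Psi)\ominus\id-\psi\qquad\text{on }Q\cap\tau^{-1}(Q).
\end{equation}
On this set $\Re w\in(-0.77,-0.23)$, whereas $I_+(0.45)=[-0.2,0.7]$. Its image by $\tau$ has $\Re w>0.23$, whereas $I_-(0.45)=[-0.7,0.2]$. So in (\ref{fatou}) the maps $h_+$ and $h_-^{-1}$ are evaluated well inside $\cW_+$ and $\cW_-$ respectively. By (ii) and (iv), the right hand side is holomorphic in $(\psi,\mathbf e)$ and is $O(\|\mathbf e\|)+o(1)$ for $\sup|\psi|<r_0$.

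Compose this right hand side with the operator $\cD$ of Lemma \ref{diff}. By the Cauchy estimates, we get a contraction of the ball $\sup|\psi|\le r_0/2$ when $\cB$ is small and $N\le\infty$ is large. From now on, $\psi$ is its fixed point. It solves (\ref{fatou}), is holomorphic in $\mathbf e$, and is real when $\mathbf e$ is. It is $o(1)$-close to the solution for $N=\infty$, which is $O(\|\mathbf e\|)$.

\emph{Step 2: the limit equation.} Let $X\in B_+$. The first step of the forward orbit of $\Psi(X)$ involves $f_+\circ\Psi(X)$, which is controlled by (iii) and (iv). After the translation, the point has $\Re w>0.72$. So all the later evaluations of $h_+$ and $h_-^{-1}$ take place in $\cW_+\cap\cW_-$. The same holds for the backward orbit of $\Psi(X)$ when $X\in B_-$, since $F_N^{-1}$ begins with $h_-$. By (ii), the limits
\[K_\pm=\lim_{j\to\infty}\tau^{\mp j}\circ F_\infty^{\pm j}\circ\Psi\]
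exist on $B_\pm$. They are $O(\|\mathbf e\|)$-close to the identity, and holomorphic in $\mathbf e$ for the supremum norm. By (\ref{fatou}) they commute with $\tau$ on $B_\pm\cap\tau^{-1}(B_\pm)$. So they define maps on $\overline{V_\rho}$, with values in $V_{2\rho}$ if $\cB$ is small. Put
\[\cF_\infty(\mathbf e)=K_+\ominus\id-K_-\ominus\id\in\cE_\rho.\]
We have $\cF_\infty(0)=0$. Let $\dot\psi$ be the derivative of $\psi$ at $0$ in the direction $\mathbf e$, and let $\phi=\Pi(f_++k-f_-\circ\tau)$, with $f_\pm$ associated to $(e,0)$. The derivatives of $K_+$ and $K_-$ in this direction are
\[\dot\psi+\sum_{j\ge0}\phi\circ\tau^j\qand\dot\psi-\sum_{j<0}\phi\circ\tau^j.\]
Their difference is $\mathcal L(\mathbf e)$ on $B_+\cap B_-$, hence everywhere by analyticity. So $D\cF_\infty(0)=\mathcal L$. Observe that $\cF_\infty$ does not depend on $(Z_u)$.

\emph{Step 3: the orbits for finite $N$.} We work in the coordinate $s\in\C$ and put $m=\lfloor\sqrt N\rfloor$. We claim that
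\begin{equation}\label{orbits}
\begin{aligned}
\tau^{m-N}\circ F_N^{N-m}\circ\Psi&=\Gamma_1\circ K_++o(1)&&\text{on }B_+,\\
\tau^m\circ F_N^{-m}\circ\Psi&=K_-+o(1)&&\text{on }B_-.
\end{aligned}
\end{equation}
Indeed, let $W_j=\tau^{-j}F_N^j\Psi(X)$. For fixed $j_0$, we have $W_{j_0}=K_+(X)+O(1/j_0)+o(1)$. By the definition of $g_N$, (ii) and Fact \ref{tail},
\[W_{j+1}=W_j+\tfrac1NZ_{j/N}(W_j)+O\big(\min(j,N-j)^{-2}\big)\]
for $j_0\le j<N-m$, as long as $W_j$ stays near the trajectories $\Gamma_u(V_{2\rho})\subset V_a$. Lemma \ref{euler} gives the first line, on letting $N$ and then $j_0$ tend to infinity. For the second, the steps after the $j_0$-th one deviate from $\tau^{-1}$ by $O(1/j_0+m/N)$ in total.

Fix $L$ such that $G$ moves $s$ by less than $L-4$ on $V_{3\rho}$. On $Q((-m-L-1,-m+L+1),5a)$, the map $F_N$ is $o(1)$-close to $\tau$. As in Step 1, it has a straightening map $\Theta=\id+o(1)$ on $Q((-m-L,-m+L),4a)$, holomorphic in $\mathbf e$ and real when $\mathbf e$ is. Put
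\[\Phi_+=\tau^m\circ\Theta^{-1}\circ\tau^{-N}\circ F_N^{N-m}\circ\Psi\qand\Phi_-=\tau^m\circ\Theta^{-1}\circ F_N^{-m}\circ\Psi.\]
Both $\Psi$ and $\Theta$ straighten $F_N$, which commutes with $\tau^N$. So $\Phi_\pm$ commutes with $\tau$ and defines a map on $\overline{V_\rho}$. Hence
\[\cF_N(\mathbf e)=(G^{-1}\circ\Phi_+)\ominus\id-\Phi_-\ominus\id\]
is a real holomorphic map from $\cB$ to $\cE_\rho$. By (\ref{orbits}) and Lemma \ref{control},
\begin{equation}\label{close}
\limsup_{N\to\infty}\ \sup_\cB\|\cF_N-\cF_\infty\|\le C\delta,
\end{equation}
where $C$ depends only on $G$ and $\rho$.

\emph{Step 4: conclusion.} Let $\eta>0$, and let $\mathcal R$ be the right inverse of Lemma \ref{onto}. The map $e\mapsto e-\cF_\infty(\mathcal Re)$ vanishes to second order at $0$. Fix a small closed ball of radius $r_1$ in $\cE_\rho$ on which it is $\frac14$-Lipschitz, and whose image by $\mathcal R$ satisfies the bound of Fact \ref{word}. Then choose $\delta$ small, and then $N$ large. By (\ref{close}) and the Cauchy estimates, $e\mapsto e-\cF_N(\mathcal Re)$ is a contraction of this ball. Its fixed point gives a real $\mathbf e$ such that $\Phi_+=G\circ\Phi_-$.

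Restrict to real points and extend $\Theta$ to $\tilde V$ by the dynamics. On the open set formed by the points $\tau^{-m}\Phi_-(X)$, with $X$ real and interior to $B_+\cap B_-$, the last equality reads
\[\tau^{-N}\circ F_N^N\circ\Theta=\Theta\circ G.\]
By analyticity, $\Theta\circ\tau^N=\tau^N\circ\Theta\circ G$ on $\tilde V$. By Lemma \ref{crit} with $T=\tau^N$, the map $G$ is a total renormalization of $F_N$. The domain is bounded by two graphs, since $\Theta$ is $C^1$-close to the identity near $s=-m$ and we may replace $\Theta$ by $\Theta\circ\tau^{-m}$. Finally, $F_N$ is a $t$-word of size $(\rho_1,\eta)$ by Fact \ref{word}.
\end{proof}

This completes the proofs of Theorems \ref{D} and \ref{A}.

\section{Density on the ball}
In this section we prove Theorem \ref{B}. The letters $h_j$ will be replaced by linear maps, so that no surgery is needed. We start with a way to insert local models by polynomial perturbations.

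\begin{lemma}\label{hermite}
Let $b_1,\dots,b_l\in\R^n$ be distinct, let $c>0$ be small and let $R>1$. There are $\ell,C>0$ with the following property. If $F$ is real, holomorphic and bounded by $1$ on the complex balls $B(b_j,c)$, then for each $N$ there is a real polynomial $P$ such that $|P|\le C\sqrt N$ on $B(0,R)$ and $|P-F|\le CN^{-10}$ on each $B(b_j,\ell)$.
\end{lemma}
\begin{proof}
Take real polynomials $p_j$ with $p_j(b_i)=\delta_{ij}$. We may assume $|p_j|\ge\frac12$ on $B(b_j,c)$. Let $T_j$ be the Taylor polynomial of degree $m-1$ of $Fp_j^{-m}$ at $b_j$, and put $P=\sum p_j^mT_j$. Then $|P|\le C_0^m$ on $B(0,R)$ and on the $B(b_j,c)$, for some $C_0>1$. Also $P-F$ vanishes to order $m$ at each $b_j$. By the Schwarz lemma, $|P-F|\le2(C_0\ell/c)^m$ on $B(b_j,\ell)$. Take $\ell=cC_0^{-21}$ and $m=\lceil\log N/(2\log C_0)\rceil$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{B}]
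\emph{Step 1: a word approximating $G$.} Write the points of $\R^n$ as $(s,y)\in\R\times\R^{n-1}$, and put $S_\eta(s,y)=(s,y_1+\eta s,y_2,\dots,y_{n-1})$. Let $\mathfrak a$ be the space of polynomial fields independent of $s$. The spaces $\mathfrak a$ and $(S_1)_*\mathfrak a$ generate the Lie algebra of all polynomial fields. Indeed, after a linear change of coordinates they consist of the fields independent of $s$ and of $y_1$ respectively. For a coordinate field $\partial\neq\partial_s$ we have $[s^j\partial_{y_1},q(y)\partial]=s^j(\partial_{y_1}q)\,\partial$, and the case $\partial=\partial_s$ is symmetric.

The maps $(G(uX)-G(0))/u$, together with paths of affine maps, join $G$ to the identity among analytic embeddings. The balls which they sweep lie in $\R^n$, so the Oka--Weil theorem applies to the generating fields. We can therefore argue as in Lemma \ref{control}. We obtain a complex neighborhood $U$ of $\B^n$, independent of $\delta$, near the closure of which $G$ is $\delta/2$-close to a composition
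\[W=\exp(Z_{2K})\circ S_{\sigma_{2K}}\circ\dots\circ\exp(Z_1)\circ S_{\sigma_1},\qquad Z_j\in\mathfrak a,\quad\sigma_j\in\{-1,0,1\}.\]

\emph{Step 2: a parabolic map with prescribed transitions.} On $\B^n$ write $x_1+ix_2=re^{i\theta}$ and $y=(r-\frac12,x_3,\dots,x_n)$. Let $q=r^K\sin K\theta$ and $\xi=\varepsilon q^2\partial_\theta$, with $\varepsilon$ small. The field $\xi$ is polynomial and tangent to the sphere. The function $w=-\cot(K\theta)/(\varepsilon Kr^{2K})$ satisfies $\xi=\partial_w$ in the coordinates $(w,y)$. Along the circle $\{y=0\}$ we meet in turn points $o_1,b_1,\dots,o_{2K},b_{2K}$, with $w(o_j)=0$ and $w(b_j)=\infty$.

Let $k=q^4(1-|x|^2)k'$, where $k'$ is a small polynomial field, and put $g_\infty=\exp(\xi)\circ\exp(k)$. In the coordinates $(w,y)$ we have $g_\infty=\tau+O(\|k'\|/(1+|w|^2))$, uniformly for small $|y|$ and $|\Im w|$. So the limits $K_j^\pm=\lim\tau^{\mp l}\circ g_\infty^{\pm l}$ exist on a complex neighborhood of $o_j$. They depend holomorphically on $k'$ in any finite dimensional space. Put $E_j=K_j^+\circ(K_j^-)^{-1}$, which is defined near $0$.

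At $k'=0$ we have $E_j=\id$, and the derivative of $E_j$ with respect to $k'$ is $\sum_lk\circ\tau^l$. The $1$-jet at $0$ of this sum is continuous in $k'$ for the $C^1$ norm on $\B^n$. Smooth fields supported near the points $o_j$ give arbitrary values to these $2K$ jets. By the Weierstrass theorem, so do the fields of some finite dimensional space of polynomials. By the implicit function theorem, there are arbitrarily small $k'$ and $\eta>0$ such that
\[E_j(0)=0\qand DE_j(0)=S_{\eta\sigma_j}\qquad\text{for all }j.\]
We fix them. For a small $\lambda>0$, put $\Lambda(s,y)=\lambda(s,\eta y)$, write $\Lambda_*Z_j=v_j(y)\partial_s+Y_j(y)$, and let $A_j=\exp(\Lambda_*Z_j)$. As $\lambda\to0$,
\begin{equation}\label{scale}
\Lambda^{-1}\circ A_{2K}E_{2K}\cdots A_1E_1\circ\Lambda\to W\qquad\text{near }\overline U.
\end{equation}

\emph{Step 3: unfolding.} Near $b_j$ we use the chart $(1/w,y)$. Consider there
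\[X_{j,N}=\Big(1+\frac{v_j(y)}N\Big)\Big(1+\frac{\pi^2w^2}{N^2}\Big)\partial_w+\frac{Y_j(y)}N.\]
This field equals $\xi+O(1/N)$ on a ball $B(b_j,c)$ which does not depend on $\lambda$. In the coordinate $s$ of (\ref{zoom}), it equals $\partial_s+\frac1N\Lambda_*Z_j$. Apply Lemma \ref{hermite} to $(X_{j,N}-\xi)/(1-\sum x_i^2)$. We get polynomial fields $P_N$ which vanish on the sphere, tend to $0$ on $B(0,R+1)$, and satisfy
\[\xi+P_N=X_{j,N}+O(N^{-10})\qquad\text{on }B(b_j,\ell).\]
Here $\ell$ does not depend on $\lambda$, and we take $\lambda\ll\ell$. The map $g=\exp(\xi+P_N)\circ\exp(k)$ belongs to $\Diff^\omega(\B^n)$. It satisfies assertion 1 if $\varepsilon$ and $k'$ were chosen small and $N$ is large.

Let $X$ be $O(\lambda)$-close to $(K_j^-)^{-1}(0)$, and let $N\to\infty$. Over any fixed number of steps, the orbits of $g$ converge to those of $g_\infty$. In $B(b_j,\ell)$, the error $O(N^{-10})$ becomes $O(N^{-8})$ in the coordinates $(s,y)$, and $\exp(k)$ is controlled by Fact \ref{tail}. So Lemma \ref{euler} applies to $\tau^{-l}g^l(X)$ for $l_0\le l\le N-l_0$, with the field $\Lambda_*Z_j$. Letting $N$ and then $l_0$ tend to infinity gives
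\[g^N\to(K_{j+1}^-)^{-1}\circ A_j\circ K_j^+.\]
Hence $g^{2KN}$ tends to $(K_1^-)^{-1}\circ A_{2K}E_{2K}\cdots A_1E_1\circ K_1^-$.

Let $\psi$ be the affine part at $0$ of $(K_1^-)^{-1}\circ\Lambda$, in the Euclidean coordinates of $\B^n$. By (\ref{scale}), assertion 3 holds with $p=2KN$ if $\lambda$ is small and $N$ is large. The orbits just described make one turn around the circle, and each step increases $s$ by nearly $1$. As $\psi(\B^n)$ has diameter $O(\lambda)$, assertion 2 holds.
\end{proof}

\section{The complex domain cannot be prescribed}
\begin{proof}[Proof of Theorem \ref{C}]
\emph{Step 1: a functional invariant.} Let $\xi=-\sum_i\sin(2\pi x_i)\partial_{x_i}$ and $G_0=\exp(\xi)$. This map has a sink $p=0$ and a source $q=(\frac12,\dots,\frac12)$, both with scalar derivative. A \emph{linearization} at such a point is an analytic parametrization of its basin by $\R^n$ which conjugates the map to a linear one. It is unique up to a linear change of coordinates. Fix linearizations $L_p$, $L_q$. Put $\kappa(\sigma,z)=\exp(\sigma\xi)(\frac14,z)$ and
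\[B=[0,1]\times[\tfrac15,\tfrac3{10}]^{n-1},\qquad\alpha=L_q^{-1}\circ\kappa,\qquad\beta=L_p^{-1}\circ\kappa.\]
Let $b\in(0,1)$, and let $\mathcal H_b$ be the Banach space of real, bounded, holomorphic maps from $\{|\Im x|<b\}\subset(\C/\Z)^n$ to $\C^n$. For small $u\in\mathcal H_b$, the map $\kappa\circ(\id+u)\circ\kappa^{-1}$ commutes with $G_0$. Cut $\T^n$ along $\{x_1=\frac14\}$ and reglue by this map, using Lemma \ref{glue} as in Section \ref{sec2}. We obtain $G_u\in\Diff_0^\omega(\T^n)$, which is conjugate to $G_0$ near its sink and near its source. The transition map $T_u$ between the corresponding linearizations satisfies
\begin{equation}\label{mather}
T_u\circ\alpha=\beta\circ(\id+u)\qquad\text{on }B.
\end{equation}

\emph{Step 2: the invariant is visible in $g$.} Assume that $G_u$ is a renormalization of $g$. We claim that $g$ has a periodic sink and a periodic source, with scalar multipliers, and with linearizations $L'_p$, $L'_q$ such that
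\begin{equation}\label{visible}
L'_p\circ T_u=L'_q\qquad\text{on }\alpha(B).
\end{equation}
Cover the graph of $H^{-1}$ by countably many analytic inverse branches $\phi$ of $H$. By compactness of $\overline\Delta$, we may use over a small trapping ball around the sink finitely many branches, defined on the whole ball. We do the same at the source. There are countably many relations of the form $\phi'\circ G_u^k=g^l\circ\phi$. So for almost every point, each relation which holds at a point of its orbit holds identically nearby. Take such an orbit through a point which corresponds to the interior of $B$.

Two of its points near the sink use the same branch $\phi$. Hence $\phi\circ G_u^k=g^l\circ\phi$ on the ball, for some $k,l\ge1$. So $\phi$ carries the sink and its linearization to a periodic sink of $g$ and a linearization of it. The same holds at the source. The relation between a backward and a forward point of the orbit then gives (\ref{visible}) on an open subset of $\alpha(B)$, after composing the linearizations with homotheties and with an iterate of $g$. Both sides are analytic, which proves the claim.

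\emph{Step 3: counting.} Let $g$ be holomorphic on $\{|\Im x|<\rho\}$. Measure its perturbations by the uniform norm on $\{|\Im x|<\rho/2\}$. Under a small perturbation the two periodic points persist, with nearly scalar multipliers. The limit $\lim A^{-j}g^{lj}$, where $A$ is the multiplier, then converges uniformly near the sink, and likewise for $g^{-1}$ near the source. So the linearizations depend analytically on $g$ and on their derivatives at $0$. By (\ref{mather}) and (\ref{visible}), $u|_B\in C^0(B,\R^n)$ is locally a Lipschitz function of these data.

Consider the maps $g$ in a given homotopy class and with a given bound on $\{|\Im x|<3\rho/4\}$. They are determined up to $e^{-3m}$ by $O(m^n)$ Fourier coefficients, each known with $O(m)$ digits. By separability, the restrictions $u|_B$ which can occur thus lie in countably many closed sets $E_i$ with the following property: for $m$ large, $E_i$ is covered by $\exp(Cm^{n+1})$ balls of radius $e^{-2m}$. The constant $C$ depends only on $n$ and $\rho$.

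Suppose that all the small $u\in\mathcal H_b$ occur. By Baire's theorem, some $E_i$ contains the restriction to $B$ of a ball of $\mathcal H_b$. Consider the real trigonometric polynomials of degree at most $cm/b$ in $\sigma$ and at most $cm$ in each other variable. By the Bernstein and Remez inequalities, they satisfy $\|u\|_{\mathcal H_b}\le e^{m/2}\|u\|_{C^0(B)}$ if $c=c(n)$ is small. They form a space of dimension at least $(cm)^n/b$. For large $m$, the set $E_i$ contains a translate of the $C^0(B)$-ball of radius $e^{-m}$ of this space. By comparing volumes,
\[(e^m/2)^{(cm)^n/b}\le\exp(Cm^{n+1}).\]
This is false for large $m$ if $b<c^n/C$.
\end{proof}

\appendix
\section{Difference equations, gluing and slow orbits}
We use the following elementary fact. Let $\alpha(s,z)$ be bounded, smooth and $1$-periodic in $s$ on a strip $\{|\Im s|<\rho\}$, and holomorphic in $z$. Its convolution with $\cot\pi s$ over the strip modulo $\Z$ is a periodic solution of $\partial q/\partial\bar s=\alpha$. It is holomorphic in $z$ and bounded by $C\sup|\alpha|$. This operation is real. It sends vector fields to vector fields, because the tangent space of $V$ does not depend on $s$.

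\begin{lemma}\label{diff}
Let $I$ be a bounded open interval of length $>1$. There is a real bounded operator $\cD$, from the bounded holomorphic fields on $Q(I\cap(I-1),\rho)$ to those on $Q(I,\rho)$, such that $(\cD\phi)\circ\tau-\cD\phi=\phi$.
\end{lemma}
\begin{proof}
Let $\lambda(\Re s)$ increase smoothly from $0$ to $1$ inside $I\cap(I-1)$. Extend $\lambda\phi$ by zero to the left and $(1-\lambda)\phi$ by zero to the right. The finite sum
\[\psi_0=\sum_{j\ge1}(\lambda\phi)\circ\tau^{-j}-\sum_{j\ge0}((1-\lambda)\phi)\circ\tau^j\]
solves the equation. So $\partial\psi_0/\partial\bar s$ is periodic, and it is $O(\sup|\phi|)$. Subtract from $\psi_0$ the periodic solution $q$ above.
\end{proof}

The next lemma is a real version, in a product situation, of Forstneri\v c's splitting lemma \cite[Theorem 4.1]{Fo}. For an arc $J$, let $J^\rho=Q(I,\rho)$, where $I$ is the $\rho$-neighborhood of $J$.

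\begin{lemma}\label{glue}
Let $(J_j)_{j\in\Z/K\Z}$, $K\ge3$, be closed arcs covering $\T$. Assume that only consecutive arcs meet, along disjoint arcs $O_j=J_j\cap J_{j+1}$ with non-empty interior. Let $\rho>0$ be small. Let $\gamma_j$ be real holomorphic maps, $\eta$-close to the identity on $O_j^\rho$. If $\eta$ is small enough, there are real holomorphic maps $\chi_j$, $O(\eta)$-close to the identity on $J_j^{\rho/2}$, such that $\chi_j=\chi_{j+1}\circ\gamma_j$ on $O_j^{\rho/4}$.
\end{lemma}
\begin{proof}
Let $c_j=\gamma_j\ominus\id$, and let $(\lambda_j(\Re s))_j$ be a partition of unity subordinate to the interiors of the $J_j$. The fields $\lambda_{j+1}c_j-\lambda_{j-1}c_{j-1}$ on $J_j^\rho$ have consecutive differences $c_j$. So their $\bar s$-derivatives agree on the overlaps. Subtracting the solution $q$, we get holomorphic fields $a_j=O(\eta)$ with $a_j-a_{j+1}=c_j$.

By the Cauchy estimates, $(\id\oplus a_{j+1})\circ\gamma_j\circ(\id\oplus a_j)^{-1}$ is $C\eta^2/\delta$-close to the identity on $O_j^{\rho-\delta}$, provided $\eta\ll\delta$. Repeat this step with $\delta_l=2^{-l}\rho/8$ for $l\ge0$. The errors satisfy $\eta_{l+1}\le C\eta_l^2/\delta_l$, so $\eta_l\le4^{-l}\eta$ if $\eta$ is small. The compositions of the successive maps $\id\oplus a_j$ converge to the required $\chi_j$.
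\end{proof}

\begin{lemma}\label{euler}
Let $(Z_u)_{0\le u\le1}$ be a smooth family of holomorphic vector fields whose flow $(\Gamma_u)$ is defined on a compact set $E$. Let $U$ be a small neighborhood of the union of these trajectories, and let $W\in E$. Let $(W_j)_{j_0\le j\le N-j_1}$ be a sequence which, as long as it stays in $U$, is defined and satisfies
\[|W_{j+1}-W_j-\tfrac1NZ_{j/N}(W_j)|\le C\min(j,N-j)^{-2}.\]
If $\epsilon=|W_{j_0}-W|+1/j_0+1/j_1+j_0/N$ is small enough, then the sequence stays in $U$ and $|W_j-\Gamma_{j/N}(W)|=O(\epsilon)$, uniformly in $W$, $j$ and $N$.
\end{lemma}
\begin{proof}
The points $\Gamma_{j/N}(W)$ satisfy the same inequality, with right hand side $O(N^{-2})$. So the distances $d_j$ between the two sequences satisfy $d_{j_0}=O(\epsilon)$ and
\[d_{j+1}\le(1+C'/N)\,d_j+C'\min(j,N-j)^{-2}.\]
By induction, $d_j\le e^{C'}\big(d_{j_0}+2C'/j_0+2C'/j_1\big)$.
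\end{proof}

\begin{thebibliography}{NRT78}
\bibitem[AL92]{AL} E.~Anders\'en and L.~Lempert. On the group of holomorphic automorphisms of $\C^n$. \emph{Invent. Math.} 110 (1992), 371--388.
\bibitem[BFP22]{BFP} P.~Berger, A.~Florio and D.~Peralta-Salas. Steady Euler flows on $\R^3$ with wild and universal dynamics. arXiv:2202.02848.
\bibitem[BGH22]{BGH} P.~Berger, N.~Gourmelon and M.~Helfter. Every diffeomorphism is a total renormalization of a close to identity map. arXiv:2210.09064.
\bibitem[BT22]{BT} P.~Berger and D.~Turaev. Generators of groups of Hamiltonian maps. arXiv:2210.14710.
\bibitem[Fo03]{Fo} F.~Forstneri\v c. Noncritical holomorphic functions on Stein manifolds. \emph{Acta Math.} 191 (2003), 143--189.
\bibitem[GM26]{GM} M.~Garrido and P.~Mart\'in. Universal dynamics in a family of celestial mechanics models. arXiv:2610.09966.
\bibitem[GT10]{GT} V.~Gelfreich and D.~Turaev. Universal dynamics in a neighborhood of a generic elliptic periodic point. \emph{Regul. Chaotic Dyn.} 15 (2010), 159--164.
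\bibitem[GTS07]{GTS} S.~Gonchenko, D.~Turaev and L.~Shilnikov. Homoclinic tangencies of arbitrarily high orders in conservative and dissipative two-dimensional maps. \emph{Nonlinearity} 20 (2007), 241--275.
\bibitem[Ke71]{Ke} N.~Kerzman. H\"older and $L^p$ estimates for solutions of $\bar\partial u=f$ in strongly pseudoconvex domains. \emph{Comm. Pure Appl. Math.} 24 (1971), 301--379.
\bibitem[KT59]{KT} A.~N.~Kolmogorov and V.~M.~Tikhomirov. $\epsilon$-entropy and $\epsilon$-capacity of sets in function spaces. \emph{Uspekhi Mat. Nauk} 14 (1959), no.~2, 3--86.
\bibitem[La89]{La} P.~Lavaurs. \emph{Syst\`emes dynamiques holomorphes: explosion de points p\'eriodiques paraboliques.} Thesis, Orsay, 1989.
\bibitem[NRT78]{NRT} S.~Newhouse, D.~Ruelle and F.~Takens. Occurrence of strange Axiom A attractors near quasi periodic flows on $T^m$, $m\ge3$. \emph{Comm. Math. Phys.} 64 (1978), 35--40.
\bibitem[RT71]{RT} D.~Ruelle and F.~Takens. On the nature of turbulence. \emph{Comm. Math. Phys.} 20 (1971), 167--192.
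\bibitem[Tu15]{Tu} D.~Turaev. Maps close to identity and universal maps in the Newhouse domain. \emph{Comm. Math. Phys.} 335 (2015), 1235--1277.
\bibitem[Yo95]{Yo} J.-C.~Yoccoz. Petits diviseurs en dimension 1. \emph{Ast\'erisque} 231 (1995).
\end{thebibliography}
\end{document}
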